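\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}

\title[Mean curvature flow through quadratic cones]{Uniqueness of mean curvature flow through quadratic cone singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider weak mean curvature flows with singularities modeled on minimizing quadratic cones, such as the Simons cone. We show that the level set flow does not fatten at these singularities. In particular the flow of a closed hypersurface is unique as long as each of its singularities is cylindrical or quadratic. We also show that no cone close to a minimizing quadratic cone fattens.
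\end{abstract}

\maketitle

\section{Introduction}

A closed hypersurface in $\R^{n+1}$ moving by mean curvature becomes singular in finite time. The level set flow of Chen-Giga-Goto~\cite{CGG} and Evans-Spruck~\cite{ES} continues it past this time, but it may develop an interior, or \emph{fatten}, which reflects non-uniqueness of the evolution. By Ilmanen-White~\cite{IW} this can happen for smooth initial data, so one would like to know which singularities preserve uniqueness. Hershkovits-White~\cite{HW} proved that fattening cannot begin at singularities near which the flow moves in one direction. By Choi-Haslhofer-Hershkovits~\cite{CHH}, their work with White~\cite{CHHW}, and in full generality Bamler-Lai~\cite{BL}, this covers all multiplicity one cylindrical singularities. For hypersurfaces with isolated conical singularities, Chodosh, Daniels-Holgate and Schulze~\cite{CDS} proved short time uniqueness if the cone does not fatten and the expander coming out of it is smooth. Smoothness is automatic for $n\le 6$.

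In this paper we consider the simplest singularities whose tangent flow is itself singular. Vel\'azquez~\cite{Ve} constructed flows whose tangent flow is the Simons cone; see also \cite{GS,St,Hu}, and \cite{Liu} for closed examples. A minimizing cone does not move (see \cite{Di,Il2}), so here the expander is singular and \cite{CDS} does not apply. Angenent-Daskalopoulos-Sesum~\cite{ADS} constructed one symmetric continuation for some of Vel\'azquez's solutions, and Fang-Han~\cite{FH} recently proved uniqueness of such tangent flows. To our knowledge it has remained open whether the flow itself is unique after such a singularity.

Our main result answers this question for all minimizing quadratic cones, with no symmetry assumption. The inner and outer flows are recalled in Section~\ref{sec:weak}.

\begin{theorem}\label{thm:main}
Let $\Gamma\subset\R^{n+1}$ be a smooth closed embedded hypersurface with outer flow $M$. Suppose that at each singular point of $M$ with $0<t\le T$, some tangent flow is, for negative times and with multiplicity one, a round shrinking sphere or cylinder, or a static minimizing quadratic cone. Then the inner, outer and level set flows of $\Gamma$ coincide on $[0,T]$. Moreover the level set flow equals $M$ on $[0,T+\delta]$ for some $\delta>0$, so the fattening time is larger than $T$.
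\end{theorem}

The proof only uses that the singularity is close to a quadratic cone. Call a point $x_0$ of a hypersurface $\Gamma$ \emph{$\epsilon$-quadratic} if there is a minimizing quadratic cone $\cC$ such that for all small $r$, the set $r^{-1}(\Gamma-x_0)\cap (B_2\setminus B_1)$ is a graph with $C^3$ norm less than $\epsilon$ over a rotation of $\cC$. The rotation may depend on $r$.

\begin{theorem}\label{thm:initial}
There is an $\epsilon=\epsilon(n)>0$ with the following properties.
\begin{enumerate}
\item Let $\Gamma$ be the boundary of a compact region, smooth except at finitely many $\epsilon$-quadratic points. Then for a short time the level set flow of $\Gamma$ equals its outer flow, and so does not fatten.
\item Let $\cC'$ be a cone whose link is smooth and $\epsilon$-close in $C^3$ to the link of a minimizing quadratic cone. Then $\cC'$ does not fatten, and at most one smooth self-expander is asymptotic to $\cC'$.
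\end{enumerate}
\end{theorem}

One might try to show, as in \cite{CDS}, that the flow becomes smooth at once, and then build barriers over it. Under our hypotheses there is no reason for this to hold. The vertex could persist and move, open up to either side of the cone, or cross from one side to the other through further singularities at arbitrarily small scales.

We use instead the idea with which Nandakumaran-Sz\'ekelyhidi~\cite{NS} proved uniqueness in the Plateau problem near quadratic cones. They measure the difference of two solutions against $|x|^{\frac{2-n}{2}}$, and blow up at the smallest scale at which the density is still close to that of the cone. The contradiction comes from the fact that leaves of the Hardt-Simon foliation approach each other more slowly than this rate. We weight the distance from the level set flow to $M$ by the same power of this conical scale. If the flows differ, we blow up at a point where the weighted distance is almost maximal, and obtain one of the following:
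\begin{itemize}
\item The static cone.
\item A static smooth leaf of the Hardt-Simon foliation.
\item An ancient flow, possibly singular, whose mean curvature has a definite sign and size along the parabolic boundaries of arbitrarily large cylinders.
\end{itemize}
In each case the weighted distance turns out to be much larger somewhere else. For the first two we use supersolutions of the linearized equation, in the spirit of Stolarski~\cite{St}. For the third, which has no counterpart in \cite{NS}, we compare with time translates of the flow, as in \cite{HW}. The list comes from Proposition~\ref{prop:ancient}, which replaces the theorem of Simon-Solomon~\cite{SS} used in \cite{NS}. The closest earlier result is due to Park~\cite{Pa}, for smooth ancient flows on one side of the cone. Our non-concentration estimate is a parabolic relative of those of Sz\'ekelyhidi~\cite{Sz} and Edelen-Sz\'ekelyhidi~\cite{EdSz}.

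Quadratic cones that are not minimizing evolve non-uniquely~\cite{Il2}, so minimality is a natural hypothesis. We do not treat other minimizing cones, or cylinders $\cC\times\R^k$. These can have further slowly growing Jacobi fields, which Lemma~\ref{lem:linear} excludes in our case.

\section{Notation and Preliminaries}

\subsection{Weak flows}\label{sec:weak}
We write $X=(x,t)$ for points of spacetime and $N_t$ for the time slices of a set $N$. Let $P_R(X)=B_R(x)\times(t-R^2,t]$ and $P_R=B_R\times(-R^2,0)$. A \emph{cylinder} is a set $Q=\overline\Omega\times[t_1,t_2]$ with $\Omega$ bounded and open, and $\partial_pQ$ is its parabolic boundary. Rescalings of spacetime are parabolic.

A \emph{weak set flow} is a closed subset of spacetime that stays disjoint from every compact smooth flow from which it is initially disjoint. The level set flow of a closed set is the largest weak set flow starting from it. We use the following facts, see \cite[\S10]{Il}, \cite{HW,HW2}.
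\begin{itemize}
\item[(W1)] Supports of Brakke flows, and local Hausdorff limits of weak set flows, are weak set flows.
\item[(W2)] For $t'<t$, the slice $N_t$ lies within distance $\sqrt{2n(t-t')}$ of $N_{t'}$.
\item[(W3)] Two weak set flows that are disjoint on $\partial_pQ$ are disjoint in $Q$. Also, a weak set flow has no first interior contact with a \emph{strict barrier}. This is a moving $C^2$ hypersurface whose velocity exceeds its mean curvature, both measured in the direction pointing away from the flow.
\end{itemize}

Brakke flows will be $n$-dimensional, integral and unit-regular, and we denote a flow and its spacetime support by the same letter. A point is \emph{regular} if near it the flow is smooth with multiplicity one. The Gaussian ratio $\Theta_M(X,R)$ is non-decreasing in $R$, and is constant only if $M$ is self-similar about $X$ at earlier times. Brakke flows with locally bounded area form a compact class, their supports converge, and the convergence is smooth near regular points of the limit \cite{Il,SW,Wh}. We need two further consequences of White's regularity theorem~\cite{Wh}, the second of which also uses pseudolocality~\cite{INS}.
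\begin{itemize}
\item[(B1)] Suppose that the Gaussian ratios of $M$ are at most a fixed constant less than $2$. If $X\in M$ and $M\cap P_\ell(X)$ lies in a thin enough slab, relative to $\ell$, then $X$ is regular and $M\cap P_{\ell/2}(X)$ is a smooth graph with small norms.
\item[(B2)] If in a ball the initial slice is regular and is a $C^3$-small graph, then in a smaller ball the flow remains a $C^{2,\alpha}$-small graph for a definite time.
\end{itemize}

A \emph{boundary flow} is a Brakke flow $M$ whose support is $\partial K$ for a closed subset $K$ of spacetime, such that near each regular point $K$ contains exactly one side of $M$.

Let $U$ be a compact region and $K$ its level set flow. The \emph{outer flow} of $\Gamma=\partial U$ is $\partial K$. The \emph{inner flow} is $\partial K'$, where $K'$ is the level set flow of $\overline{U^c}$. The sets $K,K'$ cover spacetime, and $K\cap K'$ is the level set flow of $\Gamma$. If $\Gamma$ is smooth, then $\partial K$ is the support of a Brakke flow starting from $\Gamma$, see \cite[Appendix]{HW} and \cite[\S2.3]{CDS}.

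For $\Gamma$ as in our theorems, choose smooth regions $U_k$ that decrease to $U$ and contain it in their interiors. We take their boundaries to have bounded area ratios, and to converge to $\Gamma$ as measures and smoothly on the regular part. Then $K\subset\inte K_k$ and $K=\bigcap K_k$. So the outer flows $\partial K_k$ subconverge to a Brakke flow $M$ with support $\partial K$, and this is the flow meant in Theorem~\ref{thm:main}. It is a boundary flow. Indeed, near a regular point $\partial K_k$ is a single smooth sheet with $K_k$ on one side, and this side persists in the limit.

\begin{lemma}\label{lem:slide}
Let $M=\partial K$ be a boundary flow, let $\{O_1,O_2\}=\{\inte K,K^c\}$, and let $N$ be a weak set flow. Suppose that $(y,t-h)\in O_1$ and $(y,t+h)\in O_2$ for all $(y,t)\in N\cap\partial_pQ$. Then for each $(x,t)\in N\cap Q$ there is a point $(x,t')\in M$ with $|t-t'|<h$.
\end{lemma}
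\begin{proof}
By (W3), $N\cap Q$ is disjoint from the two time translates of $M$ by $\pm h$. Hence the set of points of $N\cap Q$ where the hypothesis fails is compact and relatively open, and misses $\partial_pQ$. By (W2) it has no earliest point, so it is empty. The segment from $(x,t-h)$ to $(x,t+h)$ therefore meets $\partial K$.
\end{proof}

\begin{theorem}[{\cite[\S1.3]{BL}}]\label{thm:BL}
Suppose that a tangent flow of a Brakke flow $M$ at $X$ is a multiplicity one round sphere or cylinder. Then near $X$ the support of $M$ is the graph $\{t=u(x)\}$ of a continuous function.
\end{theorem}

\subsection{Jacobi fields}
For a smooth flow with unit normal $\nu$, let $H=-\operatorname{div}\nu$ be the normal velocity, and set
\[ \cL=\Delta+|A|^2,\qquad \Box=\partial_t-\cL, \]
where $\partial_t$ is the derivative along the normal motion. Solutions of $\Box u=0$ are called Jacobi fields, and $H$ is one.

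\begin{lemma}\label{lem:compare}
Let $M$ be smooth near a cylinder $Q$, and let $\Phi>0$ be a smooth function near $Q$ with $\Box\Phi\ge c_0>0$ along $M$. Let $w>0$ be small, depending on $c_0$ and on bounds for $\Phi$ and for the $C^2$ geometry of $M$. If a weak set flow satisfies $\dist(x,M_t)<w\Phi$ on $\partial_pQ$, then it does so in $Q$.
\end{lemma}
\begin{proof}
The signed distance $d$ to $M_t$ satisfies $(\partial_t-\Delta_{\R^{n+1}})d=|A|^2d+O(d^2)$. So along $\{G=0\}$, where $G=\pm d-w\Phi$, we have
\[ G_t-|\nabla G|\operatorname{div}\frac{\nabla G}{|\nabla G|}=-w\Box\Phi+O(w^2)<0. \]
These two hypersurfaces are strict barriers, and we apply (W2) and (W3).
\end{proof}

\subsection{Quadratic cones and the Hardt-Simon foliation}
Let
\[ \cC=\{(x',x'')\in\R^{p+1}\times\R^{q+1}: q|x'|^2=p|x''|^2\},\qquad n=p+q+1, \]
be area minimizing, so that $n\ge7$. Let $\Sigma$ be its link and $r=|x|$. On $\cC$ we have $\cL r^a=(a-\gamma)(a-\gamma^-)r^{a-2}$, where
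\[ \sigma=\frac{2-n}{2},\qquad \gamma=\sigma+\tfrac12\sqrt{n^2-8n+8},\qquad \gamma^-=2\sigma-\gamma. \]
Thus $-2\le\gamma<-1$ and $\gamma-\sigma\ge\frac12$. We fix
\[ \kappa=1-\gamma\in(2,3],\qquad m=n+2\gamma\ge3,\qquad \eta=\tfrac1{20}. \]
The density $\Theta_0$ of $\cC$ is also the largest Gaussian ratio of the static flow $\cC$. It equals $e_pe_q/e_{p+q}$, where $e_k$ is the entropy of $S^k$. The $e_k$ decrease from $\sqrt{2\pi/e}$ to $\sqrt2$ by \cite{Sto}, so $\sqrt2<\Theta_0<2$.

\begin{theorem}[\cite{HS}, see also \cite{NS}]
Each side of $\cC$ contains a smooth connected minimal hypersurface $S_\pm$, invariant under $O(p+1)\times O(q+1)$, which meets each ray on that side once and transversally. After scaling, $S_\pm$ is outside a ball the graph over $\cC$ of $\pm r^\gamma+O(r^{\gamma-\alpha})$ for some $\alpha>0$, with the corresponding derivative estimates.
\end{theorem}

Let $f$ be the function on $\R^{n+1}$, homogeneous of degree $\kappa$, with $f=\pm1$ on $S_\pm$ and $f=0$ on $\cC$. Let $S_s=\{f=s\}$, with $\nu$ pointing towards increasing $f$. Euler's identity $\kappa f=|\nabla f|\,x\cdot\nu$ and the asymptotics show that $f$ is $C^1$, with
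\[ |\nabla f|\simeq r^{\kappa-1}\ \text{ on }\R^{n+1},\qquad |\nabla f|=r^{-\gamma}\ \text{ on }\cC. \]
On $S_s$ we have $r\ge c|s|^{1/\kappa}$, and the geometry is bounded at scale $r$. Replacing $f$ by $-f$ amounts to exchanging $p$ and $q$, so our statements about $f$ also hold for $-f$.

\begin{lemma}\label{lem:functions}
The following hold with constants independent of $s$.
\begin{enumerate}
\item Let $V(x)=(x',0)$. Then $\cL(V\cdot\nu)\ge c/r$ on every $S_s$.
\item If $s\ne0$, $a>\gamma^-$ and $a\neq\gamma$, then there is a function $F_a\simeq r^a$ on $S_s$ with $\cL F_a=\operatorname{sign}(a-\gamma)r^{a-2}$ and $|\nabla^kF_a|\le Cr^{a-k}$ for $k\le 2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The leaf is generated by a curve in the $(|x'|,|x''|)$ quadrant. Its normal $(\cos\vartheta,-\sin\vartheta)$ satisfies
\[ \vartheta'=\frac{p\cos\vartheta}{|x'|}-\frac{q\sin\vartheta}{|x''|} \]
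with respect to arclength. For $s\ne0$ the curve leaves an axis orthogonally, and this equation keeps $\vartheta$ in $(0,\pi/2)$ afterwards. Since $V$ is linear and the leaf is minimal,
\[ \cL(V\cdot\nu)=2\sum_iD_{e_i}V\cdot D_{e_i}\nu=\frac{2p\cos^3\vartheta}{|x'|}+\frac{2q\sin^3\vartheta}{|x''|}\ge \frac cr. \]

(2) By scaling take $|s|=1$. The function $\phi=|x\cdot\nu|\simeq r^\gamma$ satisfies $\cL\phi=0$. With $J=|x'|^p|x''|^q$, we have $\cL(\phi G)=(\phi J)^{-1}(\phi^2JG')'$ for invariant $G$. Set $I=(\phi^2J)^{-1}\int_0^\cdot\phi Jr^{a-2}$, integrating along the curve from the axis. As $a>\gamma^-$, we have $I\simeq r^{a-\gamma-1}$ at infinity. Take $F_a=\phi G$, with $G=1+\int_0^\cdot I$ if $a>\gamma$, and $G=\int_\cdot^\infty I$ if $a<\gamma$. The derivative bounds follow from Schauder estimates.
\end{proof}

We also include a proof of the known fact that $\cC$ does not move.

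\begin{lemma}\label{lem:static}
A weak set flow $N$ with $N_0\subset\cC$ stays in $\cC$.
\end{lemma}
\begin{proof}
It is enough to consider $t\le1$. Comparison with large spheres gives $\dist(x,\cC)\le C/r$ on $N$. For large $R$ and any $\delta\in(0,1)$, the graphs of $\pm e^t((R/r)^3+\delta)$ over $\cC\cap\{r\ge R\}$ are strict barriers. They enclose $N$ at $t=0$, at $r=R$ and near infinity. Letting $\delta\to0$ gives $\dist(x,\cC)=O(r^{-3})$, so $f\to0$ at infinity on $N$. Comparison with $S_{\pm s}$ in large balls gives $|f|<s$ on $N$ for every $s>0$.
\end{proof}

\subsection{Non-concentration}
The next lemma controls a flow near the vertex by its behavior further out. The number $s_0$ may be negative, so the barrier has to pass through the vertex.

\begin{lemma}\label{lem:nc}
For every $\zeta\in(0,1)$ there is a $T>0$ with the following property. Let $0<\epsilon\le1$ and $|s_0|\le1$. Suppose that a weak set flow $N$ satisfies $f\le\epsilon$ in $\overline B_1\times[0,T]$ and $f\le s_0\epsilon$ on $\partial B_1\times[0,T]$. Then $f\le(s_0+\zeta)\epsilon$ on $N_T\cap B_1$.
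\end{lemma}
\begin{proof}
Write $\lambda=|s|^{1/\kappa}$, and let $\chi$ be a positive multiple of $(r^2+\ell^2)^{1-\kappa/2}$. We claim that there are $\Lambda,c_1>0$ such that
\begin{equation}\label{eq:chi}
\cL(\chi V\cdot\nu)\ge c_1\chi/r\quad\text{on }S_s,\text{ whenever }\ell\ge\Lambda\lambda.
\end{equation}
On $\cC$, the function $\chi V\cdot\nu$ is a positive multiple of $r^\gamma\psi$, where $\psi=r^\kappa\chi$. The function $z=r\psi'/\psi$ satisfies $2\le z\le\kappa$ and $rz'\ge-\frac12$. So
\[ \cL(r^\gamma\psi)=r^{\gamma-2}\psi\,\big(z(z+m-2)+rz'\big)\ge5r^{\gamma-2}\psi. \]
This is uniform in $\ell$, so \eqref{eq:chi} holds on $S_s\cap\{r\ge\Lambda_1\lambda\}$ for a large $\Lambda_1$. On the rest of $S_s$ we have $r|\nabla\chi|+r^2|\nabla^2\chi|\le C(\Lambda_1/\Lambda)^2\chi$, and \eqref{eq:chi} follows from Lemma~\ref{lem:functions}(1) for large $\Lambda$.

Let $\chi_0,\theta,\beta$ be small constants, chosen in this order. Define
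\[ \chi(r,t)=\beta\epsilon(r^2+\ell^2)^{1-\kappa/2},\qquad \ell^2=\Lambda^2\lambda^2+\ell_0^2,\qquad \beta\epsilon\,\ell_0^{2-\kappa}=\chi_0, \]
so that $\chi\le\chi_0$. Here $s=s(t)$ decreases strictly from $2\epsilon$ to $(s_0+\zeta/2)\epsilon$ according to
\[ s'=-\theta\beta\epsilon(\lambda/\ell)^{\kappa-2}. \]
The time this takes is at most
\[ \frac{1}{\theta\beta\epsilon}\int_{-2\epsilon}^{2\epsilon}\Big(\Lambda^{\kappa-2}+\frac{\beta\epsilon}{\chi_0}|s|^{\frac2\kappa-1}\Big)ds\le T, \]
with $T$ independent of $\epsilon$ and $s_0$. We translate time so that it ends at $t=T$.

Let $\Psi_t(x)=x-\chi(|x|,t)V(x)$, which is $C^1$-close to the identity, and let $Z_t=\Psi_t(S_{s(t)})$. Suppose that $s(t)\ne0$. By \eqref{eq:chi}, for small $\chi_0$ the mean curvature of $Z_t$ satisfies
\[ H\le-c_1\chi/r+C\chi^2/r\le-c_1\chi/(2r). \]
Its normal speed is at most $C|s'|r^{1-\kappa}+Cr|\partial_t\chi|$. The function $\chi r^{\kappa-2}$ increases with $r$, and $r\ge c\lambda$, so $|s'|\le C\theta\chi r^{\kappa-2}$. Also $|\lambda\lambda'|\le\theta\chi_0$, so $|\partial_t\chi|\le C\theta\Lambda^2\chi/r^2$. For small $\theta$ the speed is therefore at most $c_1\chi/(4r)$. Thus $Z_t$ is a strict barrier for flows lying below it, that is, in $\{f\circ\Psi_t^{-1}<s(t)\}$.

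On $\overline B_1$ we have $|f\circ\Psi_t^{-1}-f|\le C\chi r^\kappa\le C\beta\epsilon\le\zeta\epsilon/4$ for small $\beta$. So $N$ lies strictly below $Z_t$ at the starting time and along $\partial B_1$. The same is then true for the translates $Z_t+v$ with $|v|\le d$, for some $d>0$. By (W3) a first contact of $N$ with $Z_t$ can only occur at a time $t_*$ with $s(t_*)=0$. But before $t_*$ the flow avoids all the translates, so by (W2) $N_{t_*}\cap B_1$ has distance at least $d$ from $Z_{t_*}$. Hence there is no contact, and $f\le(s_0+\zeta)\epsilon$ at time $T$.
\end{proof}

\subsection{Jacobi fields on $\cC$}
Let $\cF$ be the compact class of Brakke flows on $\R^{n+1}\times(-\infty,0)$ whose Gaussian ratios are all at most $\Theta_0$.

\begin{lemma}\label{lem:linear}
There is an $\alpha>0$ with the following property. Let $M_i\in\cF$ converge to $\cC$, let $\epsilon_i\to0$, and suppose that for all $R\ge1$
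\[ \limsup_{i\to\infty}\ \epsilon_i^{-1}\sup_{M_i\cap P_R}|f|\le CR^{\kappa+\alpha}. \]
Then there are $a,b\in\R$ and a Killing field $Y$ such that along a subsequence
\[ \epsilon_i^{-1}f-\big(a+b(r^2+2mt)+\nabla f\cdot Y\big)\to0 \]
uniformly on $M_i\cap P_R$, for each $R$.
\end{lemma}
\begin{proof}
Away from the axis $\{x=0\}$, the $M_i$ are graphs of functions $u_i=O(\epsilon_i)$ over $\cC$. Along a subsequence $u_i/\epsilon_i$ converges smoothly there, up to $t=0$, to a Jacobi field $r^\gamma v$, and $f/\epsilon_i\to v$. We have $|v|\le CR^{\kappa+\alpha}$ on $P_R$ for $R\geq1$, and
\[ v_t=v_{rr}+\frac{m-1}{r}v_r+\frac1{r^2}\Delta_\Sigma v. \]
Let $-\Delta_\Sigma\phi_j=\beta_j(\beta_j+m-2)\phi_j$ with $\beta_j\ge0$. The equation has the homogeneous solutions
\[ v_{jk}=(-t)^kr^{\beta_j}L_k^{(\beta_j+m/2-1)}\big(-r^2/4t\big)\phi_j \]
of degree $\beta_j+2k$, where the $L_k$ are Laguerre polynomials. For each $t<0$ they form an orthogonal basis of $L^2(r^{m-1}e^{r^2/4t}\,dr\,d\Sigma)$. Integration by parts shows that the coefficients of $v$ in this basis do not depend on $t$. The boundary terms at $r=\delta$ are $O(\delta^{m-2})$, since $v$ and $r\nabla v$ are locally bounded. Letting $t\to-\infty$, we see that the coefficients of degree larger than $\kappa+\alpha$ vanish.

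The eigenvalues of $-\Delta_\Sigma$ are
\[ (n-1)\Big(\frac{k(k+p-1)}p+\frac{l(l+q-1)}q\Big),\qquad k,l\ge0. \]
The first three are $0$, $n-1$ and $2(n-1)$, with $\beta_j=0$, $\kappa-1$ and $\kappa$. The second has eigenfunctions $x'_i,x''_j$, which come from translations. The third has eigenfunctions $x'_ix''_j$, which come from rotations. Since $2<\kappa\le3$, for small $\alpha$ the only other $v_{jk}$ of degree at most $\kappa+\alpha$ are multiples of $1$ and $r^2+2mt$. So $v$ has the stated form, and in particular it is continuous at the axis.

It remains to prove the convergence near the axis. Fix $R$ and $C_1$ with $|f|\le C_1\epsilon_i$ on $M_i\cap P_{2R}$. Given $\zeta$, take $T$ from Lemma~\ref{lem:nc}. If $r_0$ is small and $i$ is large, then for all $t_0\in(-R^2,0)$ we have $|f/\epsilon_i-v(0,t_0)|\le\zeta$ on $M_i\cap(\partial B_{r_0}\times[t_0-Tr_0^2,t_0])$. Lemma~\ref{lem:nc}, rescaled and applied to $\pm f$, gives $|f/\epsilon_i-v(0,t_0)|\le C\zeta$ in $B_{r_0}$ at time $t_0$, with $C$ depending only on $C_1$.
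\end{proof}

Since $f$ is $C^1$, moving $M_i$ by $\exp(-\epsilon_iY)$ removes the term $\nabla f\cdot Y$.

\subsection{Ancient flows}
Fix a metric inducing weak convergence of Radon measures on $\R^{n+1}\times(-1,0)$. For a Brakke flow $M$ with measures $\mu_t$, let $d(M)$ be the distance from $d\mu_t\,dt$ to the set of multiplicity one static flows given by rotations of $\cC$. This is continuous under convergence of flows and under rescaling. The following plays the role of the graphicality theorem for almost constant density in \cite{NS}; compare also the rigidity theorem in \cite{FH}.

\begin{lemma}\label{lem:rigid}
There are $\epsilon_0>0$ and $\tau\in(0,\frac1{10})$ such that:
\begin{enumerate}
\item A self-similar flow $M\in\cF$ with $d(M)\le\epsilon_0$ is a rotation of $\cC$.
\item No $M\in\cF$ has both $d(M)=\epsilon_0$ and $\Theta_M(0,R)\ge\Theta_0-\tau$ for all $R>0$.
\end{enumerate}
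\end{lemma}
\begin{proof}
Suppose that $M_i$ are self-similar with $0<d(M_i)\to0$. Rotate $M_i$ so that $\epsilon_i=\sup_{M_i\cap P_1}|f|$ is as small as possible. Then $M_i\to\cC$ and $\epsilon_i\to0$. Also $\epsilon_i>0$, since otherwise (B1) gives $M_i=\cC$. By self-similarity Lemma~\ref{lem:linear} applies, and the limit is homogeneous of degree $\kappa$. So $a=b=0$ and $Y$ is a rotation field. Rotating by $\exp(-\epsilon_iY)$ makes the supremum $o(\epsilon_i)$, a contradiction. This proves (1). If (2) failed for a sequence $\tau\to0$, a limit flow would be self-similar with $d=\epsilon_0$, contradicting (1).
\end{proof}

A \emph{blow-down} of $M$ is a limit of $R_i^{-1}M$ with $R_i\to\infty$.

\begin{prop}\label{prop:ancient}
Let $M\in\cF$, and suppose that all its blow-downs are rotations of $\cC$. Then one of the following holds.
\begin{enumerate}
\item After a rigid motion, $M$ is the static flow $S_s$ for some $s\in\R$.
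\item There is a $c>0$, and there are arbitrarily large $R$, with the following property. Let
\[ \mathcal U=\big(B_{2R}\times\{|t+R^2|<cR^2\}\big)\cup\big((B_{2R}\setminus \overline B_{R/2})\times(-2R^2,0)\big). \]
After a rigid motion that moves the origin by less than $R/2$, the flow $M\cap\mathcal U$ is smooth and connected. There is a $\lambda\in[R^{1/2},R]$ such that, with $\varrho(x)=\max(|x|,\lambda)$, each $P_{c\varrho(x)}(x,t)\subset\mathcal U$ meets $M$ in at most one graph, of curvature at most $1/(c\varrho)$. For one choice of normal,
\begin{equation}\label{eq:Hlower}
H\ge cR^{-2\eta}\varrho^{\gamma+\eta}\quad\text{on }M\cap\mathcal U.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
Let $E(R)$ be the minimum of $\sup_{M\cap P_R}|f\circ g|$ over rigid motions $g$ with $|g(0)|\le R$, let $g_R$ be a minimizer, and put $e(R)=R^{-\kappa}E(R)$. By assumption $e(R)\to0$ and $|g_R(0)|=o(R)$ as $R\to\infty$.

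\smallskip\noindent\emph{Step 1: choice of scales.}
Assume for now that $E(R)>0$ for large $R$. We can find $R_i\to\infty$ satisfying one of
\begin{itemize}
\item[(I)] $E(R_i)\ge\frac12R_i^{2-\eta}$, and $e(R)\le2e(R_i)$ for all $R\ge R_i$;
\item[(II)] $E(R)\le2(R/R_i)^{2-\eta/2}E(R_i)$ for all $R\ge R_i$.
\end{itemize}
Indeed, if $E(\bar R)\ge\bar R^{2-\eta}$ for arbitrarily large $\bar R$, let $R_i$ maximize $e$ over $[\bar R,\infty)$ up to a factor of $2$. This gives (I), as $\kappa>2-\eta$. Otherwise $R^{\eta/2-2}E(R)\to0$, and maximizing this function over $[i,\infty)$ up to a factor of $2$ gives (II). In both cases $e(R)\le2\epsilon_i$ for $R\ge R_i$, where $\epsilon_i=e(R_i)$.

For large $R$, the cones $g_R^{-1}\cC$ and $g_{2R}^{-1}\cC$ are within $C(e(R)+e(2R))R$ of each other on an annulus of size $R$, since both are close to $M$. A Killing field that is tangent to $\cC$ on an open set generates symmetries of $\cC$, and all symmetries of $\cC$ preserve $|f|$. By the inverse function theorem, after composing $g_{2R}$ with a symmetry, we have
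\begin{equation}\label{eq:frames}
|g_{2R}(x)-g_R(x)|\le C\big(e(R)+e(2R)\big)(R+|x|).
\end{equation}
Let $g_i=g_{R_i}$ and $M_i=R_i^{-1}g_i(M)$. Summing \eqref{eq:frames} over dyadic scales gives $|f|\le C(k+1)2^{k\kappa}\epsilon_i$ on $M_i\cap P_{2^k}$, for fixed $k$ and large $i$. We apply Lemma~\ref{lem:linear} and adjust $g_i$ to remove the Killing field. Then
\begin{equation}\label{eq:ab}
\epsilon_i^{-1}f-a-b(r^2+2mt)\to0\quad\text{uniformly on bounded subsets of }M_i.
\end{equation}
The minimality of $E(R_i)$ gives $(a,b)\ne(0,0)$.

In case (II), \eqref{eq:frames} gives for each $k$ a Killing field $Y_k$ with
\[ |a+b(r^2+2mt)+\nabla f\cdot Y_k|\le2\cdot2^{k(2-\eta/2)}\quad\text{on }\cC\cap P_{2^k}. \]
The last term on the left has mean zero on each link, so letting $k\to\infty$ gives $b=0$. Thus either $a\ne0$, or we are in case (I) with $a=0$ and $b\ne0$.

\smallskip\noindent\emph{Step 2: the case $a\ne0$.}
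Put $s_i=aE(R_i)$ and $\ell_i=\max(1,|s_i|^{1/\kappa},|g_i(0)|)=o(R_i)$. By \eqref{eq:ab}, $f\circ g_i=(1+o(1))s_i$ on $M\cap P_{L\ell_i}$ for each fixed $L$. If $\ell_i\to\infty$ along a subsequence, then a blow-down of $M$ lies in some $g^{-1}S_s$ with $s\ne0$ or $g(0)\ne0$. This is impossible, because the blow-down has its vertex at the origin. So $\ell_i$ is bounded, and in the limit $M\subset g^{-1}S_s$ for some $g$ and $s$. By (B1), $M$ is open and closed in the regular part of this static flow, with multiplicity one. This gives (1). If $E(R_i)=0$ along a sequence $R_i\to\infty$, the same argument applies with $s_i=0$.

\smallskip\noindent\emph{Step 3: the case $a=0$.}
We may assume that $b>0$. Let $\psi=H/\epsilon_i$ on $M_i$. Away from the axis $M_i\to\cC$ smoothly, and
\begin{equation}\label{eq:psi}
\psi\to2mb\,r^\gamma.
\end{equation}
Let $s=-2mb\epsilon_i$, and let $\delta$ be small. By \eqref{eq:ab}, for large $i$ we have $|f-s|\le C\delta|s|$ on $M_i\cap(B_{2\delta}\times\{|t+1|<2\delta\})$. Applying (B1) at scale $r$ around each point, we see that in $B_\delta\times\{|t+1|<\delta\}$ the flow is a covering of the static leaf $S_s$. It has one sheet, because this is so near $\partial B_\delta$. By Schauder estimates the graph function satisfies $|\nabla^ku|\le C\delta\epsilon_ir^{\gamma-k}\le C\delta r^{1-k}$ for $k\le4$. In particular $|\psi|\le Cr^{\gamma-2}$.

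Transfer the functions $F_\pm=F_{\gamma\pm\eta}$ of Lemma~\ref{lem:functions} from $S_s$ to $M_i$. We fix $\delta$ so small that on $M_i$
\[ \Box F_+\le-cr^{-2}F_+,\qquad \Box F_-\ge cr^{-2}F_-. \]
Let $|t_1+1|\le\delta/2$ and $t_0=t_1-\delta/4$. For $t_0<t\le t_1$ define
\[ \Phi=F_+-\xi(t)F_-,\qquad \xi(t)=\Lambda\Big(\frac1{t-t_0}-\frac4\delta\Big). \]
We claim that $\psi>\Phi$ in $B_{r_0}$ if first $\Lambda$ is large, then $r_0$ is small, and then $i$ is large. This holds for $t$ near $t_0$, and by \eqref{eq:psi} it holds on $\partial B_{r_0}$. At a first point of equality we have $\Box\Phi\ge0$, since $\Box\psi=0$. Therefore
\[ cr^{-2}(F_++\xi F_-)\le\Lambda(t-t_0)^{-2}F_-. \]
If $t-t_0\ge\delta/8$, this gives $r^{2\eta-2}\le C\Lambda\delta^{-2}$, which is false for small $r_0$. Otherwise $\xi\ge\Lambda/(2(t-t_0))$, and we get $t-t_0\le Cr^2$. Then $\xi F_-\ge c\Lambda r^{\gamma-2}>F_++|\psi|$ for large $\Lambda$, which contradicts $\psi=\Phi$. This proves the claim.

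At time $t_1$ the claim reads $\psi>F_+$. Together with \eqref{eq:psi}, this gives $H\ge c\epsilon_ir^{\gamma+\eta}$ on $M_i\cap R_i^{-1}\mathcal U$, with $c$ independent of $i$. In the original scale, with $R=R_i$, this is $H\ge cE(R)R^{-2-\eta}r^{\gamma+\eta}$. Set $\lambda=E(R)^{1/\kappa}$, so that $r\simeq\varrho$ on $M\cap\mathcal U$. By (I) we obtain $\lambda\ge R^{1/2}$ and \eqref{eq:Hlower}. The remaining assertions of (2) follow from the graphical descriptions over $S_s$ and $\cC$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We first prove a short time result, which takes up most of this section. Theorems~\ref{thm:main} and \ref{thm:initial} are deduced at the end.

\begin{definition}
A point of a boundary flow $M=\partial K$ is \emph{monotone} if, in a full spacetime neighborhood, $M$ is the graph $\{t=u(x)\}$ of a continuous function and $K$ contains exactly one of its two sides. A point $(x_0,0)\in M$ is \emph{$\epsilon$-quadratic} if $x_0$ is an $\epsilon$-quadratic point of $M_0$ and all nearby points $(x,0)\in M$ with $x\ne x_0$ are regular.
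\end{definition}

\begin{theorem}\label{thm:short}
There is an $\epsilon=\epsilon(n)>0$ with the following property. Let $M$ be a boundary flow with bounded area ratios, defined at least for $t\ge0$, with $M_0$ compact. Suppose that each point of $M$ at time $0$ is regular, monotone or $\epsilon$-quadratic. Then the level set flow $N$ of $M_0$ satisfies $N_t=M_t$ for all small $t\ge0$.
\end{theorem}

Being monotone is an open condition, and $\epsilon$-quadratic points are isolated in the singular set at time $0$. So the singular points of $M_0$ that are not monotone form a finite set $\mathcal Q$. Choose $r_0\le1$ so that each ball $B_{2r_0}(x_0)$ with $x_0\in\mathcal Q$ contains no other singular point of $M_0$.

Let $X=(x,t)$ with $0\le t\le 1$. If $x\in B_{r_0}(x_0)$ for some $x_0\in\mathcal Q$, we take $\Theta_0$ and $\tau$ for the cone at $x_0$, and define the \emph{conical scale}
\[ \rho(X)=\inf\big\{R\in(0,\sqrt t\,]:\Theta_M(X,R)\ge\Theta_0-\tau\big\}. \]
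If this set is empty we put $\rho(X)=|x-x_0|+\sqrt t$. For all other $x$ we put $\rho(X)=1$. Define
\begin{align*}
D(X)&=\min\Big\{\max\Big(|x-y|,\frac{|t-t'|}{\rho(X)}\Big):(y,t')\in M,\ t'\ge0\Big\},\\
\omega(X)&=\rho(X)^{-\sigma}D(X).
\end{align*}
If $\rho(X)=0$ then $X\in M$, and we set $D=\omega=0$. Both $\rho$ and $D$ scale like lengths.

We record two bounds. By (W2) we have $D\le\sqrt{2nt}+t/\rho$ on $N$. Since $\sigma<-1$ and $\rho$ is bounded, it follows that
\begin{equation}\label{eq:finite}
\omega\le C\sqrt t\quad\text{on }N.
\end{equation}
Next, for $X$ near $(x_0,0)$ with $x_0\in\mathcal Q$,
\begin{equation}\label{eq:Drho}
D(X)\le C\rho(X),
\end{equation}
where $C$ depends only on a bound for the Gaussian ratios near $(x_0,0)$. Indeed, if $\Theta_M(X,R)\ge1$ then $M_{t-R^2}$ meets $B_{CR}(x)$. In the other case of the definition of $\rho$ we use that $(x_0,0)\in M$.

The main step is the following local estimate.

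\begin{prop}\label{prop:contract}
Let $\epsilon=\epsilon(n)$ be small, let $x_0\in\mathcal Q$, and let $N$ be any weak set flow with $N_0\cap B_{2r_0}(x_0)\subset M_0$. There is a $\delta>0$ such that for $X=(x,t)\in N$ with $|x-x_0|<\delta$ and $t<\delta$,
\[ \omega(X)\le\tfrac12\sup\big\{\omega(Y):Y\in N\cap(B_{r_0}(x_0)\times[0,t])\big\}. \]
\end{prop}
\begin{proof}
Suppose not. Then there are $\epsilon_i\to0$, flows $M^i,N^i$ with $x_0=0$ and a fixed cone $\cC$, and points $X_i=(x_i,t_i)\in N^i$ violating the inequality. In particular $t_i>0$ and $\rho_i=\rho(X_i)>0$. We pass to subsequences freely. For each $i$ we may take $X_i$ as close to $(0,0)$ as we wish, and so we can arrange the following.

First, for any $\ell_i\le|x_i|+\sqrt{t_i}$, the slices $\ell_i^{-1}M^i_0$ converge to a rotation of $\cC$, in $C^3$ away from the origin. Rescalings of $M^i_0$ about other nearby points converge to a translate of such a cone, to a plane, or to the empty set. By monotonicity, the Gaussian ratios of $M^i$ in all the regions considered below are then at most $\Theta_0+o(1)$. By Lemma~\ref{lem:static}, (B1) and (B2), the flows $\ell_i^{-1}M^i$ converge to the static cone with multiplicity one. The convergence is in $C^2$ away from the axis, up to $t=0$. The limit of $\ell_i^{-1}N^i$ lies in the same cone.

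Second, if $|x_i|/\sqrt{t_i}\to\infty$ then $\Theta_{M^i}(X_i,\sqrt{t_i})\le1+o(1)$. So $|x_i|\le C\sqrt{t_i}$ whenever $\rho_i$ is given by the density condition.

We will rescale so that $\rho(X_i)=1$, and write $w_i=D(X_i)>0$ for the rescaled distance. By \eqref{eq:Drho}, $w_i\le C$. Let $Y=(y,t)\in N^i$ lie in a fixed compact set, at a time no later than that of $X_i$. For large $i$ we have $D(Y)\le2w_i\rho(Y)^\sigma$. Since $\sigma<-1$, if $\rho(Y)\ge\ell$ then there is a point $(y',t')\in M^i$ with
\begin{equation}\label{eq:near}
|y-y'|\le2w_i\ell^\sigma,\qquad|t-t'|\le2w_i\ell^{\sigma+1}.
\end{equation}
Lower bounds for $\rho$ come from smoothness. Suppose that the limit of the $M^i$ meets $P_\ell(Y)$ in at most one graph, of curvature at most $1/\ell$. Then its Gaussian ratio at $Y$ at scale $c\ell$ is less than $\frac54<\Theta_0-\tau$, so
\begin{equation}\label{eq:rholower}
\rho(Y)\ge c\ell\quad\text{for large }i.
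\end{equation}
In each case below we show that $D(X_i)<w_i$, which is absurd.

\smallskip\noindent\emph{Case 1: $t_i\le C\rho_i^2$.}
Then $|x_i|\le C\rho_i$ as well. Rescale by $\rho_i^{-1}$ about $(0,0)$, and rotate so that $M^i\to\cC$. We have $X_i\to(\bar x,\bar t)$ with $\bar x\in\cC$ and $|\bar x|+\sqrt{\bar t}\ge1$. If $\bar x=0$, then $\Theta_{M^i}(X_i,\frac12)\to\Theta_0$, contradicting $\rho(X_i)=1$. So $\bar x\ne0$, and hence $w_i\to0$.

Fix a large $L$, and let $\Omega=\{L^{-1}<r<L\}$. For $y\in\overline\Omega$ and large $i$ we have $\rho(Y)\ge c|y|$, and the speed of $M^i$ there tends to zero. So \eqref{eq:near} gives
\begin{equation}\label{eq:distbound}
\dist(y,M^i_t)\le C_0w_i|y|^\sigma
\end{equation}
on $N^i$, in $\overline\Omega$ and up to the time of $X_i$, with $C_0$ independent of $L$. Let $F=r^{\sigma-\eta}+r^{\sigma+\eta}$. Since $\gamma^-<\sigma\pm\eta<\gamma$, we have
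\begin{equation}\label{eq:F}
\cL F\le-cL^{-2}F,\qquad r^\sigma\le CF\ \text{ in }\Omega,\qquad r^\sigma\le CL^{-\eta}F\ \text{ on }\partial\Omega.
\end{equation}
Also $N^i_0\subset M^i_0$. We apply Lemma~\ref{lem:compare} with $w=w_i$ and $\Phi=C_1L^{-\eta}F$, where $C_1$ is large and independent of $L$. This gives $D(X_i)\le CL^{-\eta}F(\bar x)w_i<w_i$ for large $L$.

\smallskip\noindent\emph{Case 2: $t_i/\rho_i^2\to\infty$.}
Now $\rho_i$ is given by the density condition. So $|x_i|\le C\sqrt{t_i}$, and $\Theta_{M^i}(X_i,R)\ge\Theta_0-\tau$ for $\rho_i<R\le\sqrt{t_i}$. Let $M^{i,\ell}=\ell^{-1}(M^i-X_i)$. We claim that
\begin{equation}\label{eq:allscales}
d(M^{i,\ell_i})<\epsilon_0\ \text{ for large }i,\quad\text{whenever }\ \ell_i/\rho_i\to\infty,\ \ell_i\le\sqrt{t_i}.
\end{equation}
If $\ell_i\ge c\sqrt{t_i}$, the limit of $M^{i,\ell_i}$ is a static cone with density at least $\Theta_0-\tau>1$ at the origin. Its vertex is therefore the origin, and $d(M^{i,\ell_i})\to0$. If \eqref{eq:allscales} failed, then by continuity there would be $\ell_i'\ge\ell_i$ with $d(M^{i,\ell_i'})=\epsilon_0$, and necessarily $\ell'_i/\sqrt{t_i}\to0$. The limit of $M^{i,\ell'_i}$ would contradict Lemma~\ref{lem:rigid}(2).

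Translate and rescale so that $X_i=(0,-1)$ and $\rho(X_i)=1$. For $t<0$ the flows $M^i$ converge to some $M^\infty\in\cF$. Its blow-downs are self-similar, and they are limits of flows as in \eqref{eq:allscales}. By Lemma~\ref{lem:rigid}(1) they are rotations of $\cC$. So Proposition~\ref{prop:ancient} applies.

\smallskip\noindent\emph{Case 2a: $M^\infty$ is static.}
After a rigid motion, $M^\infty=S_s$ and $X_i=(\bar x,-1)$. If $s=0$ then $\bar x\ne0$, since $\Theta_{M^i}(X_i,\frac12)<\Theta_0-\tau$.

We first show that $w_i\to0$. Let $N^\infty$ be the limit of $N^i\cap\{t\le-1\}$. By \eqref{eq:near} and \eqref{eq:rholower}, points of $N^\infty$ with $r$ large are within $Cr^\sigma$ of $S_s$. They therefore satisfy $|f-s|\le Cr^{\sigma-\gamma}$, uniformly in time. In particular $f$ is bounded on $N^\infty$. Lemma~\ref{lem:nc}, rescaled to a large ball $B_R$, gives $|f-s|\le CR^{\sigma-\gamma}+C\zeta$ on $N^\infty\cap B_R$. Letting $R\to\infty$ and $\zeta\to0$, we get $N^\infty\subset S_s$. Hence $\bar x\in S_s$ and $w_i\to0$.

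If $s=0$, take $\Omega$ and $F$ as in Case 1. If $s\ne0$, take $\Omega=B_L$, and let $F$ be a positive extension of $F_{\sigma+\eta}$ from Lemma~\ref{lem:functions}. In both cases \eqref{eq:F} holds along $S_s$, with constants independent of $L$. For any $T$, \eqref{eq:distbound} holds in $\overline\Omega\times[-T,-1]$ for large $i$, with $C_0$ independent of $L$ and $T$. Let
\[ \Phi=C_1\big(L^{-\eta}+e^{-c'(t+T)/L^2}\big)F. \]
For small $c'$ we have $\Box\Phi>0$ on $S_s$, and hence on $M^i$ for large $i$. For large $C_1$, independent of $L$ and $T$, we have $\dist(y,M^i_t)<w_i\Phi$ on $N^i$ along the parabolic boundary. Lemma~\ref{lem:compare} gives $D(X_i)\le w_i\Phi(\bar x,-1)$. This is less than $w_i$ if we take first $L$ and then $T$ large.

\smallskip\noindent\emph{Case 2b: $M^\infty$ satisfies Proposition~\ref{prop:ancient}(2).}
Take $R$ large, use the corresponding coordinates, and let $Q=\overline B_R\times[-R^2,-1]$. Then $X_i\in Q$ and $\partial_pQ\subset\mathcal U$, and $M^i\to M^\infty$ smoothly in $\mathcal U$. Constants below are independent of $R$.

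Let $Y=(y,t)\in N^i\cap\partial_pQ$. By \eqref{eq:rholower} we have $\rho(Y)\ge c\varrho(y)$. Since $\varrho\ge R^{1/2}$ is large, both displacements in \eqref{eq:near} are small. The speed of $M^i$ near $Y$ is at most $C/\varrho$, so
\[ \dist(y,M^i_t)\le Cw_i\varrho(y)^\sigma. \]
Put $h=C_1w_iR^{2\eta}\lambda^{\sigma-\gamma-\eta}$. As $\lambda\ge R^{1/2}$ and $\gamma-\sigma\ge\frac12$,
\[ h\le C_1R^{\frac1{10}-\frac14}w_i<\tfrac12\min(w_i,1) \]
for large $R$. By \eqref{eq:Hlower}, in time $h$ the flow $M^i$ moves near $Y$, in a fixed direction, by at least
\[ chR^{-2\eta}\varrho^{\gamma+\eta}\ge cC_1w_i\varrho^\sigma. \]
So for large $C_1$, the points $(y,t-h)$ and $(y,t+h)$ lie on opposite sides of $M^i$. The part of $M^i$ near $\partial_pQ$ lies in one connected regular piece, and $M^i$ is a boundary flow. Hence the side contained in $K$ is the same for all $Y$. Lemma~\ref{lem:slide} now gives $D(X_i)\le h<w_i$.
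\end{proof}

We next treat points away from $\mathcal Q$. Suppose that $\overline B_{2\ell}(y)$ contains no singular point of $M_0$, and that $N_0\subset M_0$ in this ball. For small $t$ and $(y,t)\in N$ we have
\begin{equation}\label{eq:smooth}
\dist(y,M_t)\le Ct\sup\big\{\dist(z,M_{t'}):(z,t')\in N\cap(\overline B_\ell(y)\times[0,t])\big\}.
\end{equation}
To see this, note that the supremum tends to zero as $t\to0$, by (W2). Apply Lemma~\ref{lem:compare} with $\Phi(z,t')=|z-y|^2+\Lambda t'+\delta$ for a large $\Lambda$, and with $w$ equal to $2\ell^{-2}$ times the supremum. Then let $\delta\to0$. The constants are uniform for $y$ in compact sets that avoid the singular points of $M_0$. On such sets, for small $t$, $\rho$ is bounded above and below, and $D$ is comparable to $\dist(y,M_t)$ on $N$.

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Let $W(t)$ be the supremum of $\omega$ over $N$ up to time $t$. By \eqref{eq:finite}, $W(t)\le C\sqrt t$. Take $\delta$ from Proposition~\ref{prop:contract}. We claim that for small $t$,
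\begin{equation}\label{eq:outside}
\omega(X)\le CtW(t)\quad\text{if }X=(x,t)\in N\text{ and }\dist(x,\mathcal Q)\ge\delta.
\end{equation}
Away from the monotone singular points this follows from \eqref{eq:smooth}.

The monotone singular points at time $0$ form two disjoint compact sets, according to which side of the graph lies in $K$. Let $\Omega$ be a small neighborhood of one of them. Then $M$ is a graph $\{t=u(x)\}$ over a neighborhood of $\overline\Omega$, with $\{t<u\}\subset O_1$ and $\{t>u\}\subset O_2$ for small $|t|$. Here $\{O_1,O_2\}=\{\inte K,K^c\}$. Near $\partial\Omega$ the flow is regular and moves in one direction. By the strong maximum principle for $H$, its speed there is at least some $c>0$ for small $|t|$.

Let $X=(x,t)\in N$ with $x\in\Omega$. We may assume that $W(t)>0$, and we put $h=C_1tW(t)$. We check the hypothesis of Lemma~\ref{lem:slide} on $Q=\overline\Omega\times[0,t]$. At time $0$ it holds because $u=0$ on $N_0$. Along $\partial\Omega$ it holds for large $C_1$, by \eqref{eq:smooth} and the lower bound for the speed. So there is a point $(x,t')\in M$ with $|t-t'|<h$. As $h\le t$ for small $t$, we have $t'\ge0$, and \eqref{eq:outside} follows.

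Proposition~\ref{prop:contract} and \eqref{eq:outside} give $W(T)\le\frac12W(T)$ for small $T$. So $W(T)=0$, and $N\subset M$ up to time $T$. The reverse inclusion holds by (W1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first check that Theorem~\ref{thm:short} applies at every time $t_0\le T$. Let $X=(x_0,t_0)$ be a singular point. If it is spherical or cylindrical, then $M$ is a graph near $X$ by Theorem~\ref{thm:BL}. This graph contains regular points, so $K$ contains exactly one of its sides, and $X$ is monotone.

Suppose instead that one tangent flow at $X$ is a minimizing quadratic cone $\cC$. All tangent flows at $X$ are self-similar and belong to $\cF$. The function $R\mapsto d(R^{-1}(M-X))$ is continuous, and by Lemma~\ref{lem:rigid}(1) it has no limit points in $(0,\epsilon_0]$ as $R\to0$. It therefore tends to zero, and all tangent flows are rotations of $\cC$. By \cite{Wh} and unit regularity, the convergence is smooth away from the axis, up to and including time $t_0$. So $X$ is $\epsilon$-quadratic for every $\epsilon>0$.

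Let $N$ be the level set flow of $\Gamma$, and let $T_*$ be the supremum of the times up to which $N=M$. By (W2), and since $M$ is closed, $N_{T_*}=M_{T_*}$ if $T_*<\infty$. If $T_*\le T$, then Theorem~\ref{thm:short} at time $T_*$ contradicts the choice of $T_*$. So $T_*>T$. An interior point of some $N_t$ would give $N$ interior points in spacetime just after time $t$, while $M=\partial K$ has none. So there is no fattening before $T_*$.

Finally, the inner flow $\partial K'$ is contained in $N=K\cap K'$, which equals $M$ up to time $T_*$. At a regular point of $M$ before $T_*$, one side lies in $\inte K$ and so misses $K'$, while the other side lies in $K'$. Thus the point belongs to $\partial K'$. Up to time $T$ every singular point is a limit of earlier regular points, so $M=\partial K'$ on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:initial}]
Part (1) is Theorem~\ref{thm:short} applied to the outer flow of $\Gamma$.

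For (2), let $\Gamma$ be a closed hypersurface that equals $\cC'$ in $B_2$ and is smooth away from $0$, and let $M$ be its outer flow. Let $N$ be the level set flow of $\cC'$. Take $r_0=1$, and let $W(t)$ be the supremum of $\omega$ over $N\cap(B_1\times[0,t])$. This is finite, as in \eqref{eq:finite}. Take $\delta$ from Proposition~\ref{prop:contract}. Applying \eqref{eq:smooth} $k$ times on nested annuli gives $\omega\le C_kt^k$ on $N\cap\{\delta\le r\le1\}$. So $W(t)\le\max(\frac12W(t),C_kt^k)$, that is, $W(t)\le C_kt^k$ for small $t$.

By \eqref{eq:Drho} we have $D^{1-\sigma}\le C\omega$ near $(0,0)$. Taking $k$ large gives $D(X)=o(t)$ as $X=(x,t)\to(0,0)$ in $N$. Since $N$ is invariant under rescaling, it is contained in any limit $M'$ of rescalings of $M$ about $(0,0)$. This limit is a Brakke flow with bounded area ratios, so its time slices have no interior. Thus $\cC'$ does not fatten.

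By (B2), outside a large ball $M'_1$ is a single connected smooth graph over $\cC'$. Every smooth self-expander asymptotic to $\cC'$ lies in $N_1\subset M'_1$, so it agrees with this graph outside a ball. Self-expanders have no compact components, so any two such expanders are connected and agree on an open set. By analyticity they coincide.
\end{proof}

\end{document}
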